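\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Hh}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Closed hyperbolic manifolds without totally geodesic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed hyperbolic manifolds of every dimension $n\geq4$ that contain no closed immersed totally geodesic submanifold of dimension between $2$ and $n-1$. Their number grows super-exponentially with the volume.

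\medskip\noindent
\textit{2020 AMS Classification:} 22E40, 57K32, 20F67, 53C40.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, hyperbolic manifolds are closed, connected and orientable. A \emph{geodesic submanifold} of a hyperbolic $n$-manifold is a closed, immersed, totally geodesic submanifold of dimension $j$, with $2\leq j\leq n-1$.

Many hyperbolic $3$-manifolds have no geodesic submanifold \cite{Reid}. In dimension $n\geq4$, the known constructions always produce some. Arithmetic manifolds contain geodesic submanifolds \cite{BBKS}, and for even $n$ they contain geodesic hypersurfaces. The known non-arithmetic lattices come from reflection groups (see \cite{GMZZ} for recent examples), or from glueing arithmetic pieces along totally geodesic hypersurfaces \cite{GPS,Ag06,BT,GL,Douba}. The mirrors, or the glueing hypersurfaces, are then geodesic submanifolds.

On the other hand, a non-arithmetic manifold has only finitely many maximal geodesic submanifolds. This was proved for a large class of hybrids by Fisher, Lafont, Miller and Stover \cite{FLMS}, in dimension three by Margulis and Mohammadi \cite{MM}, and in general by Bader, Fisher, Miller and Stover \cite{BFMS}. It leaves open whether this finite number can be zero when $n\geq4$. We show that it can.

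Let $k\neq\mathbb Q$ be a totally real number field. A quadratic form $f$ over $k$ is \emph{admissible} if it has signature $(n,1)$ and its other Galois conjugates are positive definite.

\begin{thm}\label{thm:main}
For every $n\geq3$ and every admissible form $f$ of signature $(n,1)$, there is a hyperbolic $n$-manifold $M$ such that:
\begin{enumerate}
\item $M$ has no geodesic submanifold;
\item $\pi_1(M)$ is a non-arithmetic lattice contained in $\SO(f,k)$;
\item for some $c>0$ and all large $v$, the manifold $M$ has at least $v^{cv}$ pairwise non-isometric finite covers of volume at most $v$.
\end{enumerate}
\end{thm}

To our knowledge, no example satisfying (1) was known in any dimension $n\geq4$, and no hyperbolic manifold of even dimension $n\geq4$ was known to be free of geodesic hypersurfaces.

Property (1) passes to finite covers, and the field $k$ is a commensurability invariant of $M$. The upper bound of Burger, Gelander, Lubotzky and Mozes \cite{BGLM} thus gives:

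\begin{cor}
For $n\geq4$, the hyperbolic $n$-manifolds without geodesic submanifolds form infinitely many commensurability classes. The number of those with volume at most $v$ lies between $v^{cv}$ and $v^{Cv}$ for large $v$, where $c,C>0$ depend only on $n$.
\end{cor}

By the theorem of Ratner and Shah \cite{Ratner,Shah}, the closure of a complete totally geodesic immersed plane is itself totally geodesic. Hence we also have:

\begin{cor}
Every complete totally geodesic immersed plane is dense in $M$. Moreover, $M$ is commensurable neither with a reflection orbifold nor with a manifold obtained by glueing along totally geodesic boundaries.
\end{cor}

The construction resembles the one that Kolpakov and Riolo \cite{KR} used to count geometrically bounding manifolds, in that blocks are glued according to a graph. For (3), we follow them in counting by means of Margulis' commensurator theorem. As in \cite{GPS,Ag06,BT}, our blocks are pieces of arithmetic manifolds, and the glueing destroys integrality. However, their boundaries cannot be totally geodesic, or even contain a geodesic submanifold. The replacement for a geodesic hypersurface is provided by the following result.

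\begin{thm}[Proposition \ref{prop:wall}]\label{thm:wall}
Every lattice commensurable with the group of integral points of $\SO(f)$ has a convex cocompact subgroup whose limit set separates $\partial\Hh^n$ and contains no round circle.
\end{thm}

We cut arithmetic manifolds along many disjoint copies of a hypersurface associated with this subgroup. The copies are coloured by the elements of a finite orthogonal group, and are placed so that a plane entering a block can leave it through a boundary component of any prescribed colour. After the glueing, one of these colours increases a $\pp$-adic height attached to a given subspace. The height would attain a maximum along a geodesic submanifold, so there can be none.

The placement of the hypersurfaces is the main difficulty, and is carried out in Section \ref{sec:walls}. We borrow two ideas from Agol's proof of the virtual Haken conjecture \cite{Ag13}. The first is to make all the hypersurfaces compact in an infinite cover by iterated Dehn filling, before selecting disjoint ones at random. The second is to match finite covers by Wise's malnormal special quotient theorem. Section \ref{sec:wall} proves Theorem \ref{thm:wall}, and Section \ref{sec:manifolds} proves Theorem \ref{thm:main}.

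Compactness is used throughout, and we do not know the answer to the following.

\begin{quest}
For $n\geq4$, is there a cusped hyperbolic $n$-manifold of finite volume with no finite-volume immersed totally geodesic submanifold of dimension between $2$ and $n-1$?
\end{quest}

\section{Sparse families of walls}\label{sec:walls}

In this section we show how to select disjoint hypersurfaces that no plane can avoid. The result, Proposition \ref{prop:sparse}, will be used in both of the later sections.

\subsection{The lattice}

We may assume that $f$ has coefficients in the ring of integers $\cO$ of $k$. Let $G$ be the identity component of $\SO(f,\mathbb R)$, acting on $\Hh^n$, and put $G_k=G\cap\GL_{n+1}(k)$. Fix a torsion-free subgroup $\Gamma$ of finite index in $G\cap\GL_{n+1}(\cO)$. It is a uniform lattice commensurated by $G_k$.

The group $\Gamma$ is virtually compact special, and its convex cocompact subgroups are separable \cite{BHW,HW}. By weak approximation, $G_k$ is dense in $G\times\SO(f,k_\pp)$ for every prime $\pp$ of $k$.

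A \emph{$j$-plane} is a totally geodesic copy of $\Hh^j$ in $\Hh^n$.

\subsection{Walls and planes}

\begin{defn}
A \emph{wall} is a pair $w=(\Lambda,\Omega)$, where $\Lambda$ is the limit set of a convex cocompact subgroup of $\Gamma$, the set $\partial\Hh^n\setminus\Lambda$ is disconnected, and $\Omega$ is one of its components, invariant under that subgroup. The \emph{core} $C_w$ is the convex hull of $\Lambda$, and $N_w$ is the closed $1$-neighbourhood of $C_w$.
\end{defn}

Nearest point projection matches the components of $\partial\Hh^n\setminus\Lambda$ with those of $\partial N_w$, and with those of $\Hh^n\setminus N_w$. Let $B_w$ be the component of $\partial N_w$ corresponding to $\Omega$. It is a connected hypersurface dividing $\Hh^n$ into two sides. A point outside $N_w$ is \emph{positive} if it lies in the component corresponding to $\Omega$, and \emph{negative} otherwise.

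A plane \emph{crosses} $w$ if it contains both positive and negative points. This is an open condition, and implies that the plane meets $N_w$. The group $G_k$ permutes the walls. A hyperplane defined over $k$, with a chosen side, is a wall, and crossing it means meeting it transversally.

A family of walls is \emph{$\Gamma_1$-periodic} if it consists of finitely many orbits of the finite-index subgroup $\Gamma_1<\Gamma$, and \emph{periodic} if this holds for some $\Gamma_1$. Such a family is locally finite. A family is \emph{$\rho$-sparse} if the cores of distinct members are more than $\rho$ apart. We always take $\rho>4$. By separability, for every periodic family and every $\rho$ there is a finite-index normal subgroup of $\Gamma$ whose orbits on the members of the family are $\rho$-sparse.

Let $\cA$ be a sparse family. The hypersurfaces $B_w$, $w\in\cA$, cut $\Hh^n$ into \emph{tiles}, and the dual graph is a tree. A point is \emph{free} if it lies in no $N_w$. A wall $w\in\cA$ is \emph{visible} from a free point $x$ if $B_w$ borders the tile containing $x$, that is, if no other $B_{w'}$ separates $x$ from $C_w$.

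\begin{prop}\label{prop:sparse}
Let $\Gamma_1<\Gamma$ have finite index, let $2\leq j\leq n-1$, and let $\cX$ be a closed $\Gamma_1$-invariant set of $j$-planes. Let $\cW$ be the disjoint union of $\Gamma_1$-periodic families $\cW_1,\dots,\cW_s$ such that:
\begin{enumerate}
\item[(a)] no plane of $\cX$ is contained in the core of a wall of $\cW$;
\item[(b)] every plane of $\cX$ crosses some wall of $\cW_i$, for every $i$.
\end{enumerate}
Then for every $\rho$ there is a periodic $\rho$-sparse family $\cA\subset\cW$ with the following property. For all $P\in\cX$, all free points $x\in P$ and all $i$, the plane $P$ crosses a wall of $\cA\cap\cW_i$ that is visible from $x$.
\end{prop}

A wall occurring in two of the families $\cW_i$ counts as two walls at distance zero. Note that each $P\in\cX$ does contain free points. Otherwise it would lie in a single $N_w$, and hence in $C_w$.

The proof occupies the rest of the section. The space of pairs $(P,y)$, with $y\in P\in\cX$, is compact modulo $\Gamma_1$. So (b) provides $r_0,\epsilon>0$ such that:
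\begin{equation}\label{eq:cross}
\parbox{0.82\textwidth}{for every such pair and every $i$, there is $w\in\cW_i$ for which $P$ contains a positive and a negative point, both within $r_0$ of $y$ and more than $1+\epsilon$ away from $C_w$.}
\end{equation}
In particular $d(y,C_w)\leq r_0+1$. Put $D=r_0+3$. A point is \emph{deep} for a family of walls if it is at distance at least $D$ from all their cores.

\subsection{Trees in planes}

Let $H_1,\dots,H_l$ be the stabilisers in $\Gamma_1$ of representatives of the orbits in $\cW$. Choose closed round discs $D_i$ in the domain of discontinuity of $H_i$, each disjoint from its non-trivial $H_i$-translates. After conjugating the $H_i$ in $\Gamma_1$, we may assume that the closures of the complements of these discs are pairwise disjoint.

By Klein's combination theorem \cite{Maskit}, the $H_i$ generate their free product $H^*$, which is convex cocompact. Every connected subset of its limit set with more than one point lies in a translate of the limit set of some $H_i$. By (a), the convex hull $C^*$ of the limit set of $H^*$ therefore contains no plane of $\cX$. Let $\cC$ be the $\Gamma_1$-orbit of $C^*$.

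For $P\in\cX$ and $C\in\cC$, the set $\partial P\cap\partial_\infty C$ is nowhere dense in $\partial P$. Otherwise $C$ would contain arbitrarily large balls of $P$. Moving their centres into a compact set by the stabiliser of $C$, and passing to a limit, we would find a plane of $\cX$ inside $C$.

Put $\theta=\pi/12$. There are constants $\ell_0$ and $c_0$ such that the broken geodesics with segments of length at least $\ell_0$ and angles at least $\theta$ are uniform quasi-geodesics, lying within $c_0-1$ of the geodesic joining their ends. Given $\ell\geq\ell_0$, call such a path \emph{regular} if its segments have length $\ell$, and no segment has both ends within $c_0$ of the same member of $\cC$.

For every $d$, the regular paths lying within $d$ of a member of $\cC$ have bounded length. Indeed, away from its ends such a path lies within $c_0$ of that member.

\begin{lemma}\label{lem:tree}
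There is $\ell\geq\ell_0$ such that the following holds whenever $\rho\geq2(D+\ell)$. If $\cA$ is $\rho$-sparse and $x\in P\in\cX$ is deep for $\cA$, then $P$ contains an infinite binary tree rooted at $x$ whose points are all deep, and whose non-backtracking edge paths are regular.
\end{lemma}

\begin{proof}
Consider $y\in P\in\cX$ and an open cap of radius $\theta$ in the unit sphere of $T_yP$. Finitely many members of $\cC$ pass within $c_0+1$ of $y$, and their limit sets are nowhere dense in $\partial P$. So some ray with direction in the cap eventually gets more than $c_0+1$ away from all of them. This is an open condition on $P$, $y$ and the cap. By compactness and convexity of distance functions, there is a single $\ell$ for which every such cap contains the direction of a segment of length $\ell$ ending more than $c_0$ away from all the members of $\cC$ that pass within $c_0$ of $y$.

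We now grow the tree from a deep vertex $y$. At most one core of $\cA$ is within $D+\ell$ of $y$. By convexity, the distance to it is non-decreasing along the rays whose directions lie in some half-sphere of $T_yP$. This half-sphere contains three caps of radius $\theta$ at mutual distance at least $2\theta$. Two of them are at distance at least $\theta$ from the direction of the edge leading back to the root. We choose a segment as above in each of these two caps.
\end{proof}

From now on $\ell$ is fixed. Increasing $\rho$ if necessary, we assume that $\rho\geq2(D+\ell)$.

\subsection{Dehn filling}

We recall two results. The first is the malnormal special quotient theorem, combined with the Dehn filling theorem \cite{GM}.

\begin{thm}[Wise \cite{Wise}, see also \cite{AGM16}]\label{thm:msqt}
Let $\Theta$ be a hyperbolic, virtually compact special group, and let $\{Q_i\}$ be a finite almost malnormal family of quasi-convex subgroups. There are finite-index subgroups $\dot Q_i<Q_i$ with the following property. If $L_i\lhd Q_i$ has finite index and lies in $\dot Q_i$ for all $i$, then $\bar\Theta=\Theta/\langle\!\langle L_i\rangle\!\rangle$ is hyperbolic and virtually compact special, and each $Q_i/L_i$ embeds in $\bar\Theta$.
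\end{thm}

Virtually compact special groups are residually finite. Recall that the \emph{height} of a quasi-convex subgroup $H$ of a hyperbolic group is the largest number of distinct cosets $gH$ for which the groups $gHg^{-1}$ have infinite intersection. It is finite \cite{GMRS}, and vanishes exactly when $H$ is finite. The next statement collects results of \cite[Sections 2--4]{AGM09} and \cite[Appendix]{Ag13}. Cusped spaces are those of \cite{GM}, obtained by attaching combinatorial horoballs to a Cayley graph.

\begin{thm}[Agol, Groves, Manning]\label{thm:agm}
Let $H$ be an infinite quasi-convex subgroup of a residually finite hyperbolic group $\Theta$. There are a finite almost malnormal family $\{Q_i\}$ of quasi-convex subgroups, each with a finite-index subgroup conjugate into $H$, a number $\delta$ and a function $\lambda$, such that the following holds for every $R$. If the finite-index subgroups $L_i\lhd Q_i$ lie in suitable finite-index subgroups of the $Q_i$, depending on $R$, then the quotient $\pi\colon\Theta\to\bar\Theta=\Theta/\langle\!\langle L_i\rangle\!\rangle$ satisfies:
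\begin{enumerate}
\item $\bar\Theta$ is hyperbolic, and $\bar H=\pi(H)$ is quasi-convex of smaller height than $H$;
\item the cusped spaces $X$ of $\Theta$ and $\bar X$ of $\bar\Theta$ are $\delta$-hyperbolic, and $\pi$ induces isometries between their balls of radius $R$ centred at group elements;
\item an element of $\bar\Theta$ within $\bar X$-distance $d$ of a geodesic of $\bar X$ with ends in $\bar H$ is within word distance $\lambda(d)$ of $\bar H$;
\item if $g\notin H$ has word length at most $R$, then $\pi(g)\notin\bar H$.
\end{enumerate}
\end{thm}

Call a $\Theta$-invariant family $\cZ$ of edge paths in the Cayley graph \emph{transverse} to $H$ if its members are uniform quasi-geodesics and, for every $d$, their subpaths lying within $d$ of a left coset of $H$ have bounded length.

\begin{lemma}\label{lem:fill}
Let $\Theta$ be hyperbolic and virtually compact special, and let $\cZ$ be transverse to a quasi-convex subgroup $H$. Then $\Theta$ has a residually finite quotient in which $H$ has finite image and the members of $\cZ$ remain uniform quasi-geodesics.
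\end{lemma}

\begin{proof}
We argue by induction on the height of $H$. There is nothing to prove if $H$ is finite. Otherwise, choose a quotient to which both Theorems \ref{thm:msqt} and \ref{thm:agm} apply. It suffices to show that $\pi(\cZ)$ is transverse to $\bar H$ if $R$ is large.

The family $\cZ$ is transverse to each $Q_i$. Join the ends of a subpath $z$ of a member of $\cZ$ by a geodesic of $X$. Replacing its excursions into horoballs by paths in the corresponding cosets gives a uniform quasi-geodesic of $\Theta$, which fellow-travels $z$. By transversality the excursions have bounded length. Hence the members of $\cZ$ are uniform quasi-geodesics in $X$. By (2) and the local-to-global principle, for large $R$ their images are quasi-geodesics in $\bar X$, with constants independent of $R$. They are then also uniform quasi-geodesics in $\bar\Theta$.

Suppose that $\pi(z)$ lies within $d$ of a coset, which we may take to be $\bar H$. Remove from $z$ an initial and a final portion, of length bounded in terms of $d$. The image of what remains is within $d_1$ of a geodesic of $\bar X$ with ends in $\bar H$, where $d_1$ depends neither on $d$ nor on $R$. By (3), it is within word distance $d_2=\lambda(d_1)$ of $\bar H$.

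Choose $t$ so that no subpath of length $t$ of a member of $\cZ$ lies within $d_2$ of a coset of $H$, and take $R\geq t+2d_2$. Suppose that the remaining portion has consecutive vertices $z_0,\dots,z_t$. Pick $u_i$ of length at most $d_2$ with $\pi(z_iu_i)\in\bar H$. By (4), all the elements $(z_0u_0)^{-1}z_iu_i$ lie in $H$, against the choice of $t$. So the length of $z$ is bounded in terms of $d$.
\end{proof}

We apply the lemma to $\Gamma_1$, to $H^*$, and to edge paths approximating the regular paths. We then intersect the kernel with a finite-index normal subgroup whose orbits in $\cW$ are $\rho$-sparse. This gives a subgroup $K\lhd\Gamma_1$ and constants $A,\Delta$ such that, writing $Y=\Hh^n/K$:
\begin{enumerate}
\item[(K1)] $\Gamma_1/K$ is residually finite, and every $K$-orbit in $\cW$ is $\rho$-sparse;
\item[(K2)] the image in $Y$ of each core of $\cW$ has diameter at most $\Delta$;
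\item[(K3)] the ends of a regular path with $t$ segments project to points of $Y$ at distance at least $t/A-A$.
\end{enumerate}
Call a subfamily of $\cW$ \emph{stable} if it is invariant under a finite-index subgroup of $\Gamma_1$ containing $K$.

\subsection{Adding one family}

\begin{lemma}\label{lem:add}
Let $\cA\subset\cW$ be stable and $\rho$-sparse, let $1\leq i\leq s$, and let $R\geq\rho$. There are a stable family $\cN\subset\cW_i$ and a number $r'$ such that:
\begin{enumerate}
\item the cores of distinct $K$-orbits of $\cN$ have images in $Y$ more than $R$ apart;
\item if $x\in P\in\cX$ is deep for $\cA$, then a path of length at most $r'$, made of points that are free for $\cA$, joins $x$ to the core of a wall of $\cN$ crossed by $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a large integer. By (K1), there is a finite-index normal subgroup $\Gamma'$ of $\Gamma_1$, containing $K$ and preserving $\cA$, such that $Y\to M'=\Hh^n/\Gamma'$ is isometric on balls of radius $10(\ell N+R+\Delta+D)$. Call the $\Gamma'$-orbits in $\cW_i$ \emph{closed walls}, and measure distances between them using the images of their cores in $M'$. By (K2), each closed wall is within $R$ of at most $\kappa$ others, for some $\kappa\geq1$ independent of $N$ and $\Gamma'$.

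Mark each closed wall independently with probability $1/(2\kappa)$. Keep a marked wall if no other marked wall is within $R$ of it. Each closed wall is kept with probability at least $1/(4\kappa)$. Let $\cN$ be the union of the orbits that are kept. Then (1) always holds.

Let $x\in P\in\cX$ be deep, and take the tree of Lemma \ref{lem:tree}. Below each vertex of depth $N$, choose one vertex $y$ of depth $2N$, and a wall $w_y\in\cW_i$ as in \eqref{eq:cross}. Any two of these $2^N$ vertices are joined by a regular path with at least $2N$ segments. By (K2) and (K3), for large $N$ the closed walls of the $w_y$ are pairwise more than $2R+\Delta$ apart, so they are kept independently. Thus the event $E(P,x)$ that none of them is kept has probability at most
\[
\bigl(1-1/(4\kappa)\bigr)^{2^N}.
\]

Give the space of pointed $j$-planes a $G$-invariant Riemannian metric. There is a constant $C_1$ such that, if $(P',x')$ is within $e^{-C_1N}$ of $(P,x)$, then $d(x,x')\leq1$, and each point of $P$ within $2\ell N+r_0$ of $x$ is within $\epsilon$ of $P'$. In this case $P'$ crosses all the $w_y$. Choose a maximal $e^{-C_1N}$-separated set of deep pairs modulo $\Gamma'$.

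The event $E(P,x)$ depends only on the marks within distance $O(N)$ of $x$. So it shares variables with at most $e^{C_2N}$ of the events of the chosen pairs, with $C_2$ independent of $N$ and $\Gamma'$. For large $N$, the Lov\'asz local lemma \cite{EL} gives a marking for which none of these events occurs.

Given any deep pair $(P',x')$, take a nearby chosen pair $(P,x)$ and a vertex $y$ with $w_y\in\cN$. Go from $x'$ to $x$, along the tree to $y$, and then straight to the core of $w_y$. All points of the tree are deep and $D=r_0+3$, so this path consists of free points. This proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:sparse}}

We construct stable $\rho$-sparse families $\cA_i$ and numbers $r_i$ such that:
\begin{itemize}
\item[$(*_i)$] if $x\in P\in\cX$ is deep for $\cA_i$ and $i'\leq i$, then $P$ crosses a wall of $\cA_i\cap\cW_{i'}$ that is visible from $x$ and has its core within $r_i$ of $x$.
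\end{itemize}
Start with $\cA_0=\varnothing$ and $r_0$ as in \eqref{eq:cross}. Given $\cA_{i-1}$, put $R_1=r_{i-1}+D+\rho+\Delta+2$. Choose $t$ with $t/A-A>2R_1+\Delta$, and apply Lemma \ref{lem:add} to $\cA_{i-1}$ with $R=2R_1+\ell t$. Let $\cA_i$ consist of $\cN$, and of the walls of $\cA_{i-1}$ whose cores are more than $\rho$ away from all the cores of $\cN$. This family is stable, and it is $\rho$-sparse by (K1).

Let $x\in P$ be deep for $\cA_i$. Follow $t$ edges of the tree that Lemma \ref{lem:tree} gives for $\cA_i$. One end $x'$ of this path is more than $R_1$ away from all the cores of $\cN$. Indeed, otherwise both ends would be within $R_1$ of the same $K$-orbit, by the choice of $R$, and this contradicts (K2) and (K3). The points $x$ and $x'$ lie in the same tile of $\cA_i$.

By (K2), every point of the core of a discarded wall is within $\rho+\Delta$ of a core of $\cN$. Hence $\cA_{i-1}$ and $\cA_i$ have the same cores within distance $r_{i-1}+D+2$ of $x'$. So $x'$ is deep for $\cA_{i-1}$. Moreover, the walls given by $(*_{i-1})$ at $x'$ belong to $\cA_i$ and are still visible. This settles the indices $i'<i$.

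For $i'=i$, take the path from $x'$ to the core of a wall $w\in\cN$ given by Lemma \ref{lem:add}. If $w$ is visible from $x'$, we are done. If not, let $w'$ be the visible wall of $\cA_i$ that separates $x'$ from $C_w$. The path meets $B_{w'}$, so $w'\in\cN$ and $d(x',C_{w'})\leq r'+1$. The plane $P$ contains $x'$ and meets $N_w$, so it crosses $w'$. Thus $(*_i)$ holds with $r_i=\ell t+\max(r_{i-1},r'+1)$.

Finally, put $\cA=\cA_s$. A free point of $P$ that is not deep is within $D$ of a single core. Moving in $P$ away from this core, we reach a deep point of the same tile. The proposition follows from $(*_s)$. \qed

\section{A wall without planes}\label{sec:wall}

In this section we prove Theorem \ref{thm:wall}. The wall will come from a boundary component of a chamber in a sparse arrangement of hyperplanes.

\subsection{Arrangements of hyperplanes}

We need the following consequence of the description of orbit closures \cite{Ratner,Shah} and of limits of closed orbits \cite{MS}.

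\begin{thm}[Ratner, Shah, Mozes--Shah]\label{thm:ratner}
Let $2\leq j\leq n-1$, and let $\cX$ be a closed set of $j$-planes invariant under a uniform lattice. Then either $\cX$ is a finite union of closed orbits, or it contains all the $j$-planes of some $(j+1)$-plane.
\end{thm}

Fix a prime $\pp$ of $k$, and let $\Gamma(\pp)$ be the kernel of reduction modulo $\pp$ in $\Gamma$. For $1\leq i\leq n-1$, the $\pp$-integral vectors of $k^{n+1}$ congruent to the $i$-th standard basis vector are dense in $\mathbb R^{n+1}$. By compactness, there is a $\Gamma(\pp)$-periodic family $\cW_i$ of hyperplanes, normal to such vectors, such that every $2$-plane crosses one of them.

Hyperplanes taken one from each $\cW_i$ have linearly independent normals, since this holds modulo $\pp$. So they contain no common $2$-plane. Put $\cW=\bigcup_i\cW_i$ and $m=n^2$.

\begin{lemma}\label{lem:arr}
For every $\rho$, there is a union $\cA$ of at most $m$ periodic $\rho$-sparse subfamilies of $\cW$ such that every $2$-plane crosses a member of $\cA$.
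\end{lemma}

\begin{proof}
Start with one non-empty periodic $\rho$-sparse family. Suppose that $2\leq j\leq n-1$ and that every $(j+1)$-plane crosses one of the hyperplanes chosen so far. Let $\Gamma_1<\Gamma(\pp)$ be a finite-index subgroup preserving the chosen hyperplanes. By Theorem \ref{thm:ratner}, the $j$-planes that cross none of them form finitely many closed $\Gamma_1$-orbits.

Let $\cX_i$ consist of those among these $j$-planes that lie in no member of $\cW_i$. The sets $\cX_1,\dots,\cX_{n-1}$ are closed and invariant, and they cover all the orbits in question. Proposition \ref{prop:sparse}, applied to $\cX_i$ and the single family $\cW_i$, gives a periodic $\rho$-sparse family that is crossed by every plane of $\cX_i$. After adding these $n-1$ families, every $j$-plane crosses a chosen hyperplane. When we reach $j=2$, we have used $1+(n-1)(n-2)$ families.
\end{proof}

\subsection{The boundary of a chamber}

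A \emph{chamber} of $\cA$ is the closure of a component of the complement of its hyperplanes. It is a convex polyhedron.

\begin{lemma}\label{lem:qc}
There is a constant $c_1$, depending only on $\cW$, such that the following holds for all large $\rho$. If $\Sigma$ is a boundary component of a chamber of $\cA$, then the convex hull of $\Sigma$ lies within $c_1$ of $\Sigma$.
\end{lemma}

\begin{proof}
By Lebesgue's number lemma, there is $\epsilon_1>0$ such that every ball of radius $\epsilon_1$ lies in a ball of radius at most $1$ whose centre belongs to all the hyperplanes of $\cW$ meeting it. In this larger ball, every facet of a chamber is empty or a cone on the centre. So if two facets contain points $y,y'$ less than $\epsilon_1$ apart, then $y$ and $y'$ are joined by a path of length at most $2$ in the union of these facets.

Let $\sigma$ be a shortest path in $\Sigma$ of length at most $\rho/2$, with ends $a$ and $b$. It meets at most $m$ facets. As facets are convex, $\sigma$ is a concatenation of at most $m$ geodesic segments $\sigma_i$, each lying in a facet. Each $\sigma_i$ lies within $m$ of the union of $[a,b]$ and the other segments.

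The points of $\sigma_i$ within $m$ of another segment $\sigma_{i'}$ form an interval. If its length exceeds some constant $L=L(m,\epsilon_1)>8$, then its midpoint is less than $\epsilon_1$ away from $\sigma_{i'}$. The previous paragraph then provides a shortcut, which is impossible. Hence
\[
\mathrm{length}(\sigma)\leq m\bigl(d(a,b)+2m+mL\bigr).
\]
By the local-to-global principle, for large $\rho$ all shortest paths in $\Sigma$ are quasi-geodesics with constants independent of $\rho$. So $\Sigma$ is uniformly quasi-convex, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:wall}
There is a wall whose core contains no $2$-plane.
\end{prop}

\begin{proof}
A ball of radius $\rho/2$ meets at most $m$ hyperplanes of $\cA$. Comparing volumes, for large $\rho$ we find a point $x$ more than $c_1+1$ away from all the hyperplanes. Let $T$ be its chamber, and let $\Sigma$ be a component of $\partial T$. Since $\cA$ is periodic, the subgroup $H<\Gamma$ preserving $T$ and $\Sigma$ acts cocompactly on $\Sigma$. By Lemma \ref{lem:qc} it is convex cocompact, with limit set $\Lambda=\partial_\infty\Sigma$.

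Let $U$ be the union of the open half-spaces lying behind the facets of $\Sigma$, and let $\Omega$ be the union of the corresponding open discs at infinity. Nearest point projection to $T$ shows that $U$ is a component of $\Hh^n\setminus T$, with frontier $\Sigma$. The set $\Omega$ is $H$-invariant and disjoint from $\Lambda$. It is connected, because intersecting facets give intersecting discs.

A point of $\overline\Omega\setminus\Lambda$ has a half-space neighbourhood that misses $\Sigma$, and so lies in $U$. The point is therefore not in $\partial_\infty T$. It lies in the open disc behind some facet of $T$, and this facet must belong to $\Sigma$. Thus $\Omega$ is a component of $\partial\Hh^n\setminus\Lambda$.

The point $x$ is outside the convex hull of $\Sigma$. The ray from $x$ pointing away from this hull never enters $U$, and ends outside $\Lambda\cup\Omega$. So $(\Lambda,\Omega)$ is a wall. Its core lies in $T$, which contains no $2$-plane by Lemma \ref{lem:arr}.
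\end{proof}

From now on we fix such a wall $w$, and we let $H$ be its stabiliser in $\Gamma$.

\section{The manifolds}\label{sec:manifolds}

\subsection{The colours}

Choose an odd prime $\pp$ at which $f$ is unimodular, with large residue field $\mathbb F$. The group $\SO(f,\cO_\pp)$ contains $\Gamma$ and surjects onto $\SO(f,\mathbb F)$. The \emph{colours} are the elements of $\SO(f,\mathbb F)$, and the colour of an element of $\SO(f,\cO_\pp)$ is its reduction.

Extend the $\pp$-adic absolute value to $\overline{k}$ and to $\overline{k}_\pp$. For $\xi\in\bigwedge^d\overline{k}^{\,n+1}$, let $\|\xi\|$ be the largest absolute value of its coordinates. This norm is preserved by $\SO(f,\cO_\pp)$.

\begin{lemma}\label{lem:colour}
There is $g\in G_k$ with the following property. For $1\leq d\leq n$, for every non-zero decomposable $\xi\in\bigwedge^d\overline{k}^{\,n+1}$ and for each choice of sign, there is a colour $u$ such that $\|g^{\pm1}a\xi\|>\|\xi\|$ whenever $a$ has colour $u$.
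\end{lemma}

\begin{proof}
The property depends only on the double coset of $g$ modulo $\SO(f,\cO_\pp)$. By weak approximation, it is enough to find $g$ in $\SO(f,k_\pp)$. Split a hyperbolic pair $e,e^*$ off the lattice $\cO_\pp^{n+1}$, and let $\varpi$ be a uniformiser. Let $g$ send $e$ to $\varpi^{-1}e$ and $e^*$ to $\varpi e^*$, and fix their orthogonal complement.

Scale $\xi$ to have norm $1$. Its reduction represents a $d$-dimensional subspace $V$ over $\overline{\mathbb F}$. Suppose that $e^*\notin V\cup V^\perp$. Then some coordinate of $\xi$ that involves $e$ but not $e^*$ is a unit, so $\|g\xi\|>1$.

In general, $V$ and $V^\perp$ meet $\mathbb F^{n+1}$ in proper subspaces. As $\mathbb F$ is large, some isotropic line lies in neither. Take a colour $u$ moving this line to that of $e^*$. The case of $g^{-1}$ is symmetric.
\end{proof}

\subsection{The blocks}

Let $e\in\{0,1\}$. For $a\in G_k$ of colour $u$, we regard $(g^ea)^{-1}w$ as a wall of colour $u$ with \emph{marking} $g^ea$. Its translate by $\gamma\in\Gamma(\pp)$ has marking $g^ea\gamma^{-1}$, and the same colour.

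The elements of $G_k$ of a given colour are dense in $G$, and every $2$-plane crosses some $G$-translate of $w$. By compactness, there is a $\Gamma(\pp)$-periodic family $\cW^e_u$ of such walls of colour $u$, such that every $2$-plane crosses one of them. We apply Proposition \ref{prop:sparse} to the set of all $2$-planes and to the families $\cW^e_u$, as $u$ varies. This gives a periodic $5$-sparse family $\cA^e$ such that:
\begin{equation}\label{eq:visible}
\parbox{0.82\textwidth}{a $2$-plane through a free point $x$ crosses walls of $\cA^e$ of every colour that are visible from $x$.}
\end{equation}

\begin{lemma}\label{lem:match}
There are finite-index subgroups $H_0<H$ and $\Gamma^0,\Gamma^1<\Gamma(\pp)$ such that $\Gamma^e$ preserves $\cA^e$, and the stabiliser in $\Gamma^e$ of a wall of $\cA^e$ with marking $b$ is $b^{-1}H_0b$.
\end{lemma}

\begin{proof}
By separability, there is a finite-index subgroup $\Theta\lhd\Gamma(\pp)$, preserving $\cA^0$ and $\cA^1$, in which the stabiliser of a wall with marking $b$ is contained in $b^{-1}Hb$. Fix $e$, and let $Q_i$ be the stabilisers of representatives of the $\Theta$-orbits in $\cA^e$. The $Q_i$ form a malnormal family, since a non-trivial element preserving two walls has its axis in both cores. Let $\dot Q_i$ be given by Theorem \ref{thm:msqt}.

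For both values of $e$, the markings of the walls of $\cA^e$ fall into finitely many $\Theta$-orbits. So we can choose $H_0\lhd H$ of finite index such that $b^{-1}H_0b<\dot Q_i$ for every marking $b$ of the $i$-th representative. This conjugate does not depend on $b$: two markings of the same wall differ by its stabiliser in $\Gamma(\pp)$, and we may take $H_0$ normal in the finite extension of $H$ that these stabilisers generate. (The stabiliser of $w$ in $G$ is discrete, because $\Lambda$ lies in no round hypersphere, so that $H$ is Zariski dense.) Call the conjugate $L_i$.

The group $\Theta/\langle\!\langle L_i\rangle\!\rangle$ is residually finite and contains the finite groups $Q_i/L_i$. Let $\Gamma^e$ be the kernel of a map to a finite group that is injective on all of them. Then $\Gamma^e\cap Q_i=L_i$, and the statement follows because $\Gamma^e$ is normal in $\Theta$.
\end{proof}

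Let $M^e=\Hh^n/\Gamma^e$, and choose one marking for each $\Gamma^e$-orbit in $\cA^e$. Let $N^{(2)}$ be the $2$-neighbourhood of $C_w$. The markings give disjoint isometric embeddings of $N^{(2)}/H_0$ in $M^e$, one for each orbit. Each image contains a coloured copy of the closed, connected, two-sided hypersurface $B=B_w/H_0$.

\begin{defn}
The \emph{blocks} of type $e$ are the components of the manifold obtained by cutting $M^e$ along these copies of $B$.
\end{defn}

By \eqref{eq:visible}, each block has boundary components of every colour.

\subsection{Graphs and manifolds}

Take disjoint unions of copies of $M^0$ and of $M^1$ containing the same total number of copies of $B$. Choose a bijection between these two sets of hypersurfaces, and cut along all of them. For each matched pair, glue the positive side of either hypersurface to the negative side of the other, through the identity of $B$.

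Near the seams, the result is isometric to a neighbourhood of $B$ in $N^{(2)}/H_0$. It is therefore a closed orientable manifold with a hyperbolic metric.

\begin{defn}
Let $M$ be a connected component of this manifold.
\end{defn}

The manifold $M$ consists of blocks glued along a finite bipartite graph, all of whose vertices have degree at least $3$.

The lifts of the seams cut the universal cover $\Hh^n$ of $M$ into tiles. A tile is the holonomy cover of a block, and so is a tile of $\cA^e$. Hence each tile $T$ of type $e$ has a \emph{chart} $g_T\in G$, which carries it onto a tile of $\cA^e$ compatibly with the projections to the block. The chart is unique up to left multiplication by $\Gamma^e$.

Suppose that $T'$ is adjacent to $T$, across a seam that corresponds under $g_T$ to a wall with marking $g^ea$. Here we use the translates by $\Gamma^e$ of the chosen markings. Then $T'$ has a chart
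\begin{equation}\label{eq:chart}
g_{T'}=(g^{1-e}a')^{-1}g^ea\,g_T=(a')^{-1}g^{2e-1}a\,g_T,
\end{equation}
where $g^{1-e}a'$ is a marking of the matched wall. We normalise one chart to be the identity. Then all the charts lie in $G_k$, and so $\pi_1(M)<G_k$.

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $M$ has a geodesic submanifold of dimension $j$. It lifts to a $j$-plane $Z$ on which a subgroup $\Pi<\pi_1(M)$ acts cocompactly. The linear span $V$ of $Z$ has dimension $j+1\leq n$. It is spanned by attracting eigenvectors of elements of $\Pi$, so it is defined over $\overline k$. Let $\xi\in\bigwedge^{j+1}\overline{k}^{\,n+1}$ represent $V$, and define the \emph{height} of a tile by
\[
h(T)=\|g_T\,\xi\|.
\]
This does not depend on the choice of the chart. It is $\Pi$-invariant, because $\Pi$ preserves $V$ and $f$, and so multiplies $\xi$ by $\pm1$.

Each seam in the universal cover comes with an isometric copy of $N^{(2)}$. Call a point free if it lies outside all the corresponding copies of $N_w$. Since $C_w$ contains no $2$-plane, $Z$ has free points. Only finitely many $\Pi$-orbits of tiles meet $Z$. So, among the tiles containing a free point of $Z$, there is one of maximal height. Call it $T$, let $e$ be its type, and let $x\in T\cap Z$ be free.

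By Lemma \ref{lem:colour}, there is a colour $u$ such that
\[
\|g^{2e-1}a\,g_T\,\xi\|>\|g_T\,\xi\|\quad\text{for all $a$ of colour $u$.}
\]
Let $P\subset Z$ be a $2$-plane through $x$. By \eqref{eq:visible}, the plane $g_TP$ crosses a wall of colour $u$ that borders the tile $g_TT$. It therefore contains a point on the opposite side of this wall, at distance strictly between $1$ and $2$ from its core. The corresponding point of $P$ is free, and lies in the tile $T'$ adjacent to $T$ across that seam. By \eqref{eq:chart} we have $h(T')>h(T)$, a contradiction. This proves (1).

An arithmetic lattice contained in $G_k$ is commensurable with $\Gamma$, and so its quotient has geodesic hypersurfaces. Thus (2) follows from (1).

For (3) we argue as in \cite{KR}. The glueing graph of $M$ has first Betti number at least $2$, so $\pi_1(M)$ surjects onto a free group of rank $2$. Hence it has at least $(t-1)!$ subgroups of index $t$. By (2) and Margulis' theorem \cite{Margulis}, its commensurator in $\mathrm{Isom}(\Hh^n)$ contains it with some finite index $C$. By Mostow rigidity, two of these subgroups give isometric covers only if they are conjugate in the commensurator, and each has at most $Ct$ conjugates there. We obtain at least $(t-1)!/(Ct)$ pairwise non-isometric covers of volume $t\cdot\mathrm{Vol}(M)$, which proves (3). \qed

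\subsection{Concluding remarks}

\begin{rem}
The assumption $j\geq2$ is what allows the trees of Lemma \ref{lem:tree} to branch. For a closed geodesic the height is periodic, and there is no contradiction.
\end{rem}

\begin{rem}
The proof relies on separability, on sufficiently long Dehn fillings and on several compactness arguments. It gives no explicit bound for the volume of $M$, even for $n=4$.
\end{rem}

\end{document}
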